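\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\let\p=\partial
\let\O=\Omega
\let\e=\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathbf n}
\newcommand{\FF}{\mathfrak F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\sL}{\mathsf L}
\newcommand{\fin}{f_{\mathrm{in}}}

\begin{document}

\title{Mean-field derivation of the Vlasov-Maxwell system with a conductor boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ rigid charges of radius $N^{-\beta}$ which interact through the Maxwell field in a $3$D half space. The boundary is a perfect conductor which emits and absorbs them. For every $0<\beta<1/2$ we prove that typical configurations converge to the solution of the relativistic Vlasov-Maxwell system, as long as this solution stays regular and the force at the wall points toward the wall. The microscopic electromagnetic field converges locally uniformly, and for this conclusion the range of $\beta$ is sharp. The theorem also holds in the whole space, where the best earlier range known to us is $\beta<1/12$. The proof uses the half-space Glassey-Strauss representation and the kinetic weight of Cao and Kim, together with a multiscale control of slow encounters.
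\end{abstract}

\maketitle

\subsubsection*{\textbf{\large{Introduction}}}

A plasma consists of a very large but finite number of charges. Kinetic theory replaces them by a density in phase space, on the ground that each charge feels mainly the averaged field of the others. Particle-in-cell simulations go the opposite way, and replace the density by finitely many small clouds of charge. Both steps are delicate near a conducting surface, such as an electrode or the dense layer below the solar exosphere. There a charge is attracted by its own mirror image, and it sends out a sharp pulse of radiation when it is emitted or absorbed. \textit{In this paper we justify the kinetic description, starting from the dynamics of finitely many charges and their electromagnetic field.}

Let $\O=\{x\in\R^3:x_3>0\}$, $\gamma_-=\{x_3=0,\ v_3>0\}$ and $\hat v=v/\sqrt{1+|v|^2}$. The one-species relativistic Vlasov-Maxwell system (RVM) with the inflow boundary condition is
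\begin{equation}\label{Vlasov}
\p_tf+\hat v\cdot\nabla_xf+\FF[F]\cdot\nabla_vf=0\ \text{ in }(0,T)\times\O\times\R^3,\qquad f|_{t=0}=f_0,\quad f|_{\gamma_-}=\fin .
\end{equation}
The case $\fin=0$ is an absorbing wall. The force contains a constant gravity and a constant magnetic field:
\[
\FF[F]=\sL(v)F+\hat v\times B_{\rm ext}-g\mathbf e_3,\qquad \sL(v)F=E+\hat v\times B .
\]
The field $F=(E,B)$ has initial value $(E_0,B_0)$ and solves, with $(\rho,J)=\int(1,\hat v)f\,dv$,
\begin{gather}
\p_tE=\nabla\times B-4\pi J,\quad \p_tB=-\nabla\times E,\quad \nabla\cdot E=4\pi\rho,\quad\nabla\cdot B=0,\label{Maxwell}\\
E_1=E_2=B_3=0\ \text{ on }\p\O.\label{conductor}
\end{gather}
Write $x^*=(x_1,x_2,-x_3)$ and $(\mathsf MF)(x)=(-E(x^*)^*,B(x^*)^*)$. We extend fields to $\R^3$ by $F=\mathsf MF$, and charge densities as odd functions. This is the method of images, and it encodes \eqref{conductor}.

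In the whole space, the classical theory of RVM rests on the field representation of Glassey and Strauss \cite{GS}; see also \cite{BGP,KS,Pa}. Global classical solutions for large data are announced in the recent preprint \cite{OA}. With a conducting boundary, Guo \cite{Guo93} constructed weak solutions. Cao and Kim \cite{CK} extended the Glassey-Strauss representation to the half space by reflection. They combined it with a kinetic weight, which goes back to \cite{Guo95}, and obtained unique solutions with Lipschitz fields. Long-time dynamics in the half space are studied in \cite{JK}.

We now describe the particle system, which is the Abraham model \cite{Sp} in the mean-field scaling. Assume that $f_0,\fin\ge0$ are bounded and compactly supported, and that
\[
\mu=\delta_{t=0}\otimes f_0\,dx\,dv+\one_{(0,T)\times\gamma_-}\hat v_3\fin\,dt\,dx_1dx_2\,dv
\]
is a probability measure. Another total mass would only change constants. Let $(t_i^0,x_i^0,v_i^0)$, $1\le i\le N$, be independent with law $\mu$. Fix a radial $0\le\chi\in C_c^\infty(B(0,1/2))$ of integral one, and set $\chi_r=r^{-3}\chi(\cdot/r)$. Particle $i$ starts from $(x_i^0,v_i^0)$ at time $t_i^0$ and obeys
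\begin{equation}\label{Newton}
\dot x_i=\hat v_i,\qquad \dot v_i=\FF[\chi_r*F^N](t,x_i,v_i)
\end{equation}
until the first later time $t_i^1$ at which $x_i\in\p\O$. It is then removed. We call it \emph{alive} between these times. The field $F^N$ solves \eqref{Maxwell} in $\R^3$ with
\begin{equation}\label{micro}
\begin{gathered}
(\rho^N,J^N)=\chi_r*\frac1N\sum_{i\text{ alive}}\big((1,\hat v_i)\delta_{x_i}-(1,\hat v_i^*)\delta_{x_i^*}\big),\\
E^N(0)=\chi_r*E_0+\frac{x}{|x|^3}*\big(\rho^N(0)-\chi_r*\rho(0)\big),\qquad B^N(0)=\chi_r*B_0 .
\end{gathered}
\end{equation}
A charge on the wall cancels its image, so the sources satisfy the continuity equation. By symmetry $F^N$ satisfies \eqref{conductor}. The self-force and the image force are both included. Between emissions and removals, \eqref{Newton} is a Volterra system with a smooth kernel, so the dynamics is uniquely defined on $[0,T]$.

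The mean-field limit for smooth instantaneous forces is classical \cite{BH,Do}. For the Coulomb force in $\R^3$ with a cutoff at distance $N^{-\beta}$, it was proved for $\beta<1/6$ by Hauray and Jabin \cite{HJ}, for $\beta<1/3$ by Lazarovici and Pickl \cite{LP}, for $\beta<7/18$ by Gra\ss\ \cite{Gr}, and for $\beta<5/12$ by Feistl-Held and Pickl \cite{FP}. Less is known for retarded forces. For particles of fixed radius, Elskens, Kiessling and Ricci \cite{EKR} treated a scalar wave field, and Golse \cite{Go} obtained a regularized Vlasov-Maxwell system. Lazarovici \cite{La} derived RVM itself in $\R^3$ for $r=N^{-\beta}$ with $\beta<1/12$. This is the best earlier result known to us, and we know of none with a boundary. For $\beta<1/3$ each cloud overlaps many others. The charges become individual particles, smaller than their typical spacing, only when $\beta>1/3$.

\subsubsection*{\textbf{\large{Main Theorems}}}

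We compare the particles with solutions in the following class.

\begin{definition}[Regular solution and kinetic weight]\label{def:reg}
A weak solution $(f,F)$ of \eqref{Vlasov}--\eqref{conductor} is \emph{regular} on $[0,T]$ if $F\in W^{1,\infty}((0,T)\times\O)$, if $f$ and $\nabla_vf$ are bounded, and if
\begin{equation}\label{sign}
\sup\big\{\FF_3[F](t,x,v):\ 0\le t\le T,\ x\in\p\O,\ v\in\R^3\big\}<0 .
\end{equation}
The \emph{kinetic weight} is $\alpha(x,v)=\sqrt{x_3+v_3^2}$.
\end{definition}

\begin{remark}
Regular solutions are constructed for a short time in \cite[Theorem 1]{CK}, for compatible data with $f_0,\fin$ Lipschitz, $E_0,B_0$ bounded in $C^2$, and \eqref{sign} at $t=0$. Under \eqref{sign}, the weight of \cite{CK} is comparable to $\alpha$ on bounded sets. We do not assume that $T$ is small, or that $f$ vanishes near the grazing set $\{\alpha=0\}$.
\end{remark}

\begin{theorem}[conductor BC]\label{main1}
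Let $(f,F)$ be a regular solution on $[0,T]$, with $f_0,\fin$ as above. Let $r=N^{-\beta}$ with $0<\beta<1/2$. Fix a ball $\cB\subset\R^3$ and a Lipschitz function $\Psi$ on $\R^6$. There is a constant $C$ such that for all large $N$, with probability at least $1-N^{-(1-2\beta)/10}$,
\begin{gather}
\sup_{0\le t\le T}\|F^N(t)-F(t)\|_{L^\infty(\cB\cap\O)}\le N^{-(1-2\beta)/4}+CN^{-\beta},\label{res1}\\
\sup_{0\le t\le T}\Big|\frac1N\sum_{i\ \rm alive}\Psi(x_i(t),v_i(t))-\iint f(t)\Psi\,dx\,dv\Big|\le C\big(N^{-1/4}+N^{-\beta}\big).\label{res2}
\end{gather}
On the same event, every $(x_i,v_i)$ stays within $C(N^{-1/4}+N^{-\beta})$ of the characteristic of \eqref{Vlasov} issued from $(t_i^0,x_i^0,v_i^0)$, as long as both are in $\O$.
\end{theorem}

\begin{theorem}[whole space]\label{main2}
Let $(f,F)$ solve RVM on $[0,T]\times\R^3$, with $F\in W^{1,\infty}$, with $f$ and $\nabla_vf$ bounded, and with $f_0$ a compactly supported probability density. Consider \eqref{Newton}--\eqref{micro} without the wall and the images. Then the conclusions of Theorem \ref{main1} hold with $\O=\R^3$ for every $0<\beta<1/2$.
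\end{theorem}

\begin{remark}
Uniform convergence of the field fails for every $\beta\ge1/2$. If $f_0\ne0$, then with probability tending to one some particle starts at time zero at height more than $2r$. The ball of radius $r$ around it contains a charge at least $1/N$. Gauss's law gives $\sup|E^N(0)-E_0|\ge(Nr^2)^{-1}-Cr$ on the boundary of this ball.
\end{remark}

\begin{remark}
We do not decide whether the empirical measure still converges for $1/2\le\beta<1$, where the self-energy $1/(Nr)$ still tends to zero. We also do not treat diffuse or specular reflection.
\end{remark}

\subsubsection*{\textbf{\large{Difficulties and Key Ingredients}}}

As in \cite{BP,LP}, we couple the particles to independent mean-field trajectories. As in \cite{LP}, we use that Newton's law is of second order to turn a Lipschitz constant $\log N$ into a growth factor $N^{o(1)}$. Three further difficulties arise.

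\subsubsection*{$\bullet$\textbf{Loss of a derivative and the half-space representation}}
An absorbed charge radiates a shell of thickness $r$. Shifting the absorption times by $d$ may change the field by $d/r$, which is too large for a Gronwall argument. We use the Glassey-Strauss splitting of the reflected field twice. With the velocity of the \emph{source}, it gives the $L^\infty$ stability estimate of \cite{CK}, including its boundary term. From this we build a regularized mean field which is Lipschitz uniformly in $r$. With the velocity of the \emph{receiver}, it shows that the impulse on a particle depends only on positions and velocities of the sources. That integration along trajectories gains regularity is known from \cite{KS,Pa}.

\subsubsection*{$\bullet$\textbf{The image force and the kinetic weight}}
The image of a charge gives it an impulse of order $1/(Nr\alpha)$, which is large for grazing particles. Two facts used in \cite{CK} control this singularity. The life span of a particle is $O(\alpha)$, so its position is hardly affected. The velocity integral of $1/\alpha$ diverges only logarithmically, so its field is hardly affected on average.

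\subsubsection*{$\bullet$\textbf{Slow encounters}}
Most particles deviate from the mean-field trajectories by about $N^{-1/2}\ll r$. A close encounter at relative speed $w$, however, gives an impulse $1/(Nrw)$. For $\beta>1/3$ this can exceed $r$, and then the later encounters of the particle can no longer be predicted. In \cite{Gr,FP} the particles are sorted into a few classes according to their encounters. We give each particle its own tolerance, and let large tolerances spread to the particles that might be hit. We prove that this spreading is subcritical. We then cut each trajectory into short pieces, each close to a translate of a mean-field trajectory, so that only polynomially many laws of large numbers are needed.

\subsubsection*{\textbf{Notation}}
Constants $C,c>0$, and those implicit in $\lesssim$, do not depend on $N$, and $N$ is always large. We enlarge $\cB$ to a ball centered at the origin which contains a unit neighborhood of all trajectories below. We set $\psi_r=\chi_r*\chi_r$ and
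\[
h=N^{-1/2},\quad K=N^{(1-2\beta)/100},\quad \Gamma=(\log N)^{2/3},\quad\Theta(t)=e^{\Gamma t},\quad\e_N=(\log N)^{-1/3}.
\]
Then $r=K^{50}h$ and $K^{25}h\le\sqrt h$. Every fixed power of $\log N$ or of $\Theta(T)$ is $o(K)$. The \emph{grid} is the lattice of mesh $N^{-5}$, in any of the variables.

\tableofcontents

\section{Glassey-Strauss representation along a world line}

In this section we study the field of one charge and its image. A \emph{world line} is a Lipschitz curve $X:(-\infty,T]\to\cB$ which is constant for $t\le0$, has speed at most a fixed $\mathsf v<1$, and is above the wall during one time interval. With $Y=\delta(t-|x|)/|x|$, define
\[
(\phi,A)=Y*_{t,x}\big(\one_{X_3(t)>0}(1,\dot X(t))\delta_{X(t)}\big),\qquad \cF[X]=(1+\mathsf M)(-\nabla\phi-\p_tA,\nabla\times A).
\]
The sum of this current and its image is conserved. Hence $\cF[X]$ solves \eqref{Maxwell} with that source, and it is electrostatic for $t<0$.

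The retarded time $s$ of a point $(t,x)$ is defined by $t-s=|x-X(s)|=:R$. We put $\nn=(x-X(s))/R$. Note that $R$ is comparable to $|x-X(t)|$.

\begin{definition}
A \emph{retarded integral of order $m\in\{1,2\}$} is a finite sum $U[X]$ of expressions
\[
\zeta_r*_x\big(R^{-m}\Phi(\nn,\dot X(s))\one_{X_3(s)>0}\big),
\]
each evaluated at $(t,x)$ or at $(t,x^*)$. Here $\zeta\in C_c^\infty(B(0,1))$, $\zeta_r=r^{-3}\zeta(\cdot/r)$, and $\Phi$ is smooth. It may also depend smoothly on a bounded parameter $v$.
\end{definition}

Such an expression equals
\begin{equation}\label{polar}
\int_{-\infty}^t\int_{S^2}(t-s)^{2-m}(1-\nn\cdot\dot X(s))\,\Phi(\nn,\dot X(s))\,\zeta_r\big(x-X(s)-(t-s)\nn\big)\one_{X_3(s)>0}\,d\nn\,ds .
\end{equation}
So $U[X]$ is Lipschitz in $(t,x,v)$ on bounded sets with constant $Cr^{-4}$, and it is $C^1$ if $m=1$. Moving its arguments to the grid costs $O(N^{-3})$, and we ignore such errors. Moreover
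\begin{equation}\label{decay}
|U[X](t,x)|\lesssim(|x-X(t)|+r)^{-m}\qquad\text{for }x_3\ge0 .
\end{equation}
For the terms evaluated at $x^*$ this follows from $|x-y|\le|x^*-y|$ for $y_3>0$.

The identity \eqref{division} below is the Glassey-Strauss splitting in the form given in \cite{BGP}.

\begin{lemma}\label{split}
There are smooth functions $p_k,q_k$ of $x/|x|$ and of $u\in B(0,1)$ such that, with $\p_0=\p_t$,
\begin{equation}\label{division}
\p_kY=(\p_t+u\cdot\nabla)(p_kY)+q_k|x|^{-1}Y,\qquad0\le k\le3 .
\end{equation}
There are retarded integrals $\cW,U_1$ of order $1$ and $\cN,U_2$ of order $2$ such that
\begin{align}
\sL(v)\,\psi_r*\cF[X]&=(\p_t+\hat v\cdot\nabla_x)\cW[X](t,x,v)+\cN[X](t,x,v),\label{receiver}\\
\psi_r*\cF[X]&=r^{-1}U_1[X]+U_2[X].\label{crude}
\end{align}
A formula of type \eqref{crude} also holds for $\chi_r*\cF[X]$.
\end{lemma}

\begin{proof}
Let $\nn=x/|x|$ and $(p_k)_k=(1,-\nn)/(1-u\cdot\nn)$. The terms with $\delta'(t-|x|)$ in \eqref{division} cancel, and the remaining terms define $q_k$. Both sides are homogeneous of degree $-3$ in $\R^4$, so no term supported at the origin is missing. The convolution of $\Phi(\nn)|x|^{1-m}Y$ with the current of $X$ is
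\[
\frac{\Phi(\nn)(1,\dot X(s))}{R^m(1-\nn\cdot\dot X(s))}\one_{X_3(s)>0}.
\]
Taking $u=\hat v$, and $u=\hat v^*$ for the image, we get \eqref{receiver}. For \eqref{crude}, use $\p_tY=-\nabla\cdot(\nn Y)+|x|^{-1}Y$ and put all space derivatives on the mollifier.
\end{proof}

For the self-force we need a finer description. The field of a unit charge with constant velocity $u$, at displacement $x$ from the charge, is
\[
\mathcal C_u^0(x)=(E_u,u\times E_u),\qquad E_u=\frac{(1-|u|^2)x}{((1-|u|^2)|x|^2+(u\cdot x)^2)^{3/2}}.
\]
The function $\mathcal C_u=\psi_r*\mathcal C^0_u$ is odd in $x$, and $|\mathcal C_u|+|\nabla_u\mathcal C_u|\lesssim(|x|+r)^{-2}$ for $|u|\le\mathsf v$.

\begin{lemma}\label{LW}
Let $I\subset[0,T]$ be an interval. Suppose that $|\ddot X|\le C$ at those times in $(0,\sup I)$ at which $X_3>0$. Let $x(t)$, $t\in I$, be a curve in $\bar\O$ with speed at most $\mathsf v$. Then
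\[
\int_I\Big|\psi_r*\cF[X](t,x(t))-\one_{X_3(t)>0}\,\mathcal C_{\dot X(t)}(x(t)-X(t))\Big|dt\lesssim\frac1r+\int_I\frac{dt}{(x_3(t)+r)^2}.
\]
\end{lemma}

\begin{proof}
We may let the charge rest at its entry point before it enters $\O$, and at its exit point afterwards, since on the wall it cancels its image. The resulting path has at most two velocity jumps. By the Li\'enard-Wiechert formula \cite{Sp}, its field at $(t,y)$ is the sum of three terms:
\begin{itemize}
\item the velocity term $\mathcal C^0_{\dot X(s)}(y-X(s)-R\dot X(s))$, which is $O(R^{-2})$;
\item an acceleration term $O(R^{-1})$;
\item measures $O(R^{-1})\,\delta(t-t'-|y-X(t')|)$, where $t'$ is a jump time.
\end{itemize}
After mollification the second term is $O(1/r)$. The third is $O(r^{-2})$ on shells which $x(t)$ crosses in time $O(r)$. The same holds for the image.

If $s>0$ and the charge is above the wall throughout $[s,t]$, then $y-X(s)-R\dot X(s)=y-X(t)+O(R^2)$. The velocity term is then $\mathcal C^0_{\dot X(t)}(y-X(t))+O(R^{-1})$. In all other cases $R\ge t$ or $R\gtrsim|y_3|$, and for the image $R\ge y_3$. There we bound both expressions by $CR^{-2}$. After mollification this gives $C(t+r)^{-2}+C(x_3(t)+r)^{-2}$, and we integrate in $t$.
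\end{proof}

\section{The regularized mean field}

Mollifying $F$ makes an error of order $r$, while we need to follow most particles with a precision better than $r$. We therefore compare them with a regularized solution. For a bounded Lipschitz field $G$, let $f^G$ solve \eqref{Vlasov} with force $\FF[G]$. Let $F^G$ solve \eqref{Maxwell}--\eqref{conductor} with the sources of $f^G$ and initial value $(E_0,B_0)$.

\begin{proposition}\label{meanfield}
There is a field $G$ on $[0,T]\times\bar\O$ such that $G=\psi_r*F^G$ and
\[
\|G\|_{W^{1,\infty}}\le C,\qquad\|G-F\|_\infty+\|F^G-F\|_\infty+\|f^G-f\|_\infty\le Cr .
\]
\end{proposition}

\begin{proof}
\textit{Step 1.} We derive the stability estimate of \cite{CK}. Let $G$ be Lipschitz with $\|G-F\|_\infty\le1$. Then all momenta stay in a fixed ball. The difference $\tilde f=f^G-f$ has zero initial and inflow data, and is transported by $\FF[G]$ with source $\sL(v)(F-G)\cdot\nabla_vf$. So $\tilde f(t)$ and its trace are bounded by $C\int_0^t\|G-F\|_\infty$. Extend the densities by zero to $x_3<0$ and $t<0$. Then
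\[
(\p_t+\hat v\cdot\nabla_x)\tilde f=-\nabla_v\cdot H+\hat v_3\tilde f|_{x_3=0}\,\delta(x_3),\qquad H=\FF[G]f^G-\FF[F]f .
\]
The field $F^G-F$ consists of first derivatives of $Y*\int(1,\hat v)\tilde f\,dv$ and their images. Apply \eqref{division} with $u=\hat v$ and integrate by parts in $v$. These derivatives are bounded by
\[
C\iint_{|x-y|<t}\Big(\frac{|\tilde f|}{|x-y|^2}+\frac{|H|}{|x-y|}\Big)dy\,dv+C\iint_{|x-y|<t,\ y_3=0}\frac{|\tilde f|}{|x-y|}\,dy_1dy_2\,dv,
\]
with integrands taken at time $t-|x-y|$. Therefore $\|F^G(t)-F(t)\|_\infty\le C_1\int_0^t\|G-F\|_\infty$, where $C_1$ does not depend on the Lipschitz constant of $G$.

\textit{Step 2.} By \eqref{conductor} the extension of $F$ is Lipschitz, so $\|\psi_r*F-F\|_\infty\le C_2r$. Hence the map $G\mapsto\psi_r*F^G$ preserves the bound $\|G(t)-F(t)\|_\infty\le C_2re^{C_1t}$. Under this bound,
\[
\nabla(\psi_r*F^G)=\nabla\psi_r*(F^G-F)+\psi_r*\nabla F
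\]
is bounded uniformly in $r$. So is the time derivative, by \eqref{Maxwell}. We thus have an invariant convex set of fields, compact for locally uniform convergence. If $G_k\to G$ in this set, the characteristics converge, and so do their exit times by \eqref{sign}. By \eqref{polar}, \eqref{crude} and dominated convergence, the map is continuous. The Schauder-Tychonoff theorem gives a fixed point.
\end{proof}

From now on $G$ is this field. To define trajectories below the wall we do not reflect it, but use $G(t,x_1,x_2,0)$ for $x_3<0$. By \eqref{sign} there are $c_0,c_1>0$ with
\begin{equation}\label{layer}
\FF_3[G]\le-2c_0\quad\text{for }x_3\le c_1 .
\end{equation}
Let $(\bar x,\bar v)(t;z)$ be the flow of $(\hat v,\FF[G])$ starting from $z\in\R^6$ at time zero. It preserves volume and is bi-Lipschitz, uniformly in $N$. By \eqref{layer}, each trajectory is above the wall during one time interval. Let $\bar X_z$ be the world line $\bar x(\max(t,0);z)$.

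The \emph{label} $z_i$ of particle $i$ is defined by $(\bar x,\bar v)(t_i^0;z_i)=(x_i^0,v_i^0)$. We write $\bar x_i,\bar v_i,\bar X_i$ for its trajectory. By Liouville's theorem the labels are independent, with a common density bounded by $\max(\|f_0\|_\infty,\|\fin\|_\infty)$ and with bounded support. We denote by $\EE$ the average over one label. The law of $(\bar x,\bar v)(t)$ has a bounded density $\bar f(t)$, equal to $f^G(t)$ above the wall. For a function $\varphi\ge0$ of the label, set
\[
\|\varphi\|_*=\sup_{z,\,W>0}W^{-3}\,\EE\big[\varphi\one_{B(z,W)}\big],\qquad\text{so that }\EE\varphi\lesssim\|\varphi\|_* .
\]

\begin{lemma}\label{cone}
Fix $(t,x)$, and let $\bar s$ be its retarded time for $\bar X_z$. The law of $(\bar x,\bar v)(\max(\bar s,0);z)$ has a bounded density with bounded support. For every function $\Phi\ge0$ on $\R^3$,
\[
\|\Phi(\bar x(t))\|_*+\|\Phi(\bar X(\bar s))\|_*\lesssim\int_\cB\Phi .
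\]
\end{lemma}

\begin{proof}
For $|x-y|<t$ the density at $(y,v)$ is the flux $(1-\nn\cdot\hat v)\bar f(t-|x-y|,y,v)$ through the backward light cone. For $|x-y|>t$ it is $\bar f(0,y,v)$. If the label is restricted to a ball of radius $W$, then at each time the momentum is restricted to a ball of radius $CW$. Integration in $v$ gives the factor $W^3$.
\end{proof}

\section{Estimates on trajectories}

We begin with a simple form of the velocity lemma and the exit time bound of \cite{CK}. It needs no regularity of the force, so it will apply to the particles themselves.

\begin{lemma}[Velocity lemma]\label{velocity}
Suppose that on an interval $I\subset[0,T]$ we have $\dot x=\hat v$, $x\in\cB\cap\bar\O$, $|v|+|\dot v|\le C$, and $\dot v_3\le-c_0$ when $x_3\le c_1$. Then for every $t\in I$, with $\alpha(t)=\alpha(x(t),v(t))$,
\[
|I|\lesssim\alpha(t),\qquad\int_I\frac{ds}{(x_3(s)+r)^2}\lesssim\frac1{r(\alpha(t)+\sqrt r)} .
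\]
\end{lemma}

\begin{proof}
Take $I$ closed and let $\alpha_0=\alpha(t_0)=\min_I\alpha$. If $\alpha_0$ is small, then as long as $x_3\le c_1$,
\[
0\le x_3(t_0+\tau)\le\alpha_0^2+\alpha_0|\tau|-c\tau^2 .
\]
Thus $|I|\lesssim\alpha_0$, the height $c_1$ is never reached, and $\alpha\lesssim\alpha_0$ on $I$. If $\alpha_0$ is not small, these two bounds are trivial.

If $\alpha_0\le\sqrt r$, the integral is at most $|I|r^{-2}\lesssim r^{-3/2}$. Let $\alpha_0>\sqrt r$. The set $\{x_3\ge c\alpha_0^2\}$ contributes $O(\alpha_0^{-3})$. On its complement $|v_3|\ge\alpha_0/2$, and this complement consists of at most one ascent and one descent. It contributes $O(1/(r\alpha_0))$.
\end{proof}

\begin{lemma}[Encounters]\label{encounter}
Let $z,z'$ lie in a fixed bounded set, and let $w=|z-z'|$.
\begin{enumerate}
\item[(a)] If $D(t)=\bar x(t;z)-\bar x(t;z')+\zeta(t)$ with $|\zeta|+|\dot\zeta|\le cw$, then
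$\int_0^T(|D|+r)^{-2}dt\lesssim w^{-1}(\min|D|+r)^{-1}$.
\item[(b)] Fix $z$ and $y\in\R^3$, and let $S_b=\{z':\min_{[0,T]}|\bar x(t;z)+y-\bar x(t;z')|\le b\}$. Then
$\EE\one_{S_b\cap B(z,W)}\lesssim b^2W^4$ and $\|\one_{S_b}\|_*\lesssim b^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
At all times the two trajectories are at a phase space distance comparable to $w$, and their relative acceleration is $O(w)$. Cut $[0,T]$ into a bounded number of short intervals. On each one, either $|D|\gtrsim w$ throughout, or the component of $\dot D$ in some fixed direction is $\gtrsim w$ throughout. Both cases give (a).

For (b) let $b\le W$. A trajectory with label in $S_b\cap B(z,W)$ stays within $2b$ of $\bar x(t;z)+y$ for a time $\gtrsim b/W$. At each fixed time this has probability $\lesssim b^3W^3$ by Lemma \ref{cone}. The first bound follows. For $b>W$ it follows from the volume of $B(z,W)$. The second bound is proved in the same way, since all speeds are at most one.
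\end{proof}

Next we estimate how a retarded integral changes when the source and the point of observation are moved.

\begin{lemma}\label{compare}
Let $U$ have order $m$, $h\le d\le\sqrt h$ and $\eta\ge0$. Let $x,x'\in\cB\cap\bar\O$ with $|x-x'|\le cd$. Let $X=\bar X_z+\xi$ be a world line such that $\xi=0$ for $s\le0$ and
\begin{equation}\label{perturb}
|\xi(s)|\le cd,\qquad|\dot\xi(s)|\le\eta e^{-\Gamma(t-s)}+\frac{K^{-3}h}{|\bar v_3(s;z)|+\sqrt h}\qquad\text{for }0<s\le t .
\end{equation}
Then $|U[X](t,x')-U[\bar X_z](t,x)|\le\mathsf f(z)+\mathsf g(z)+\mathsf c$. Here $\mathsf f\ge0$ depends only on $U,t,x,d,\eta$, and $\mathsf g\ge0$ only on $U,t,x$. They satisfy
\begin{equation}\label{far}
\|\mathsf f\|_*\lesssim d(\log N)^{m-1}+\eta/\Gamma,\qquad\EE\mathsf g\le h .
\end{equation}
The close part $\mathsf c$ vanishes unless $|x-\bar x(t;z)|\le C(d+r)$, and
\begin{equation}\label{close}
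\mathsf c\lesssim\min\big\{d^{3-m}r^{-3},\ (|x'-X(t)|+r)^{-m}+(|x-\bar x(t;z)|+r)^{-m}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
We first compare the expressions before mollification. Let $s,\bar s$ be the two retarded times, $y=\bar X_z(\bar s)$ and $\bar R=|x-y|$. If $c$ is small, the retarded times differ by at most $d/4$, and so do the retarded positions. The indicators then agree unless $|y_3|\le d$. The velocities differ by at most $|\dot\xi(s)|+Cd$ unless $|\bar s|\le d$. So for $\bar R\ge d$ the difference is at most
\[
\frac{C\one_{\bar R\ge d}}{\bar R^m}\Big(\frac d{\bar R}+\eta e^{-\Gamma\bar R}+\one_{|y_3|\le d}+\one_{|t-\bar R|\le d}\Big)+\frac{CK^{-3}h}{\bar R^m\big(|\bar v_3(\max(\bar s,0))|+\sqrt h\big)} .
\]
We define $\mathsf f$ and $\mathsf g$ by averaging these two terms over the balls of radius $r$ around $x$ and $x^*$. Lemma \ref{cone} gives \eqref{far}, because $\int_{|v|\le C}(|v_3|+\sqrt h)^{-1}dv\lesssim\log N$.

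Let $\mathsf c$ be the contribution of the points where $\bar R<d$. They lie within $Cd$ of $\bar x(t;z)$, and $R^{-m}+\bar R^{-m}$ has integral $O(d^{3-m})$ over them. This gives the first bound in \eqref{close}. The second is proved as \eqref{decay}. A term evaluated at $x^*$ contributes to $\mathsf c$ only if a source above the wall is within $C(d+r)$ of $x^*$. In that case $x_3\lesssim d+r$, which proves the assertion on the support.
\end{proof}

\section{Slow encounters}

In this section we assign a tolerance $\delta_i$ to each particle, using only the labels. Set
\[
\delta_0=K^{20}h,\qquad w_*=K^{-1}\sqrt h,\qquad\delta_*=K^{-3}\sqrt h,
\]
and for $i\ne j$,
\[
w_{ij}=|z_i-z_j|,\qquad b_{ij}=\min_{[0,T]}|\bar x_i-\bar x_j|,\qquad\kappa_{ij}=\frac h{K^4\max(w_{ij},w_*)}\le\delta_* .
\]

\begin{definition}[Tolerances]
Given numbers $\delta_1,\dots,\delta_N$, call $i\ne j$ \emph{linked} if
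\[
b_{ij}\le\max\{K^2\kappa_{ij},K\delta_i,K\delta_j\}.
\]
Start with $\delta_i=\delta_0$ for all $i$. As long as some linked pair has $\delta_i<\kappa_{ij}$, take the first such pair and raise $\delta_i$ to $\kappa_{ij}$. This stops after finitely many steps, and the final values are the \emph{tolerances}. We call $i\ne j$ \emph{twins} if $w_{ij}\le w_*$.
\end{definition}

Thus $\delta_0\le\delta_i\le\delta_*$, and $\kappa_{ij}\le\delta_i$ for all linked pairs. Twins are linked, since $b_{ij}\le w_*=K^2\kappa_{ij}$, so their tolerance is $\delta_*$. By a \emph{level} we mean a number $\delta=2^k\delta_0\le\delta_*$ with $k\ge0$ an integer.

\begin{proposition}\label{typical}
Let $\mathcal P$ be a deterministic family of at most $N^C$ bounded functions of the label. With probability at least $1-CK^{-12}$, no particle has two twins, and every $\varphi\in\mathcal P$ satisfies
\begin{equation}\label{P1}
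\Big|\frac1N\sum_j\varphi(z_j)-\EE\varphi\Big|\le(\log N)^2\big(h(\EE|\varphi|^2)^{1/2}+h^2\|\varphi\|_\infty\big).
\end{equation}
On the same event, every nonnegative $\varphi\in\mathcal P$ and every level $\delta$ satisfy
\begin{align}
\frac1N\sum_j\varphi(z_j)&\le2\EE\varphi+Kh^2\|\varphi\|_\infty,\label{P2}\\
\frac1N\sum_{j:\ \delta_j>\delta}\varphi(z_j)&\le K^{-10}(h/\delta)^2\|\varphi\|_*+Kh^2\|\varphi\|_\infty.\label{P3}
\end{align}
\end{proposition}

\begin{proof}
Some particle has two twins with probability $\lesssim N^3w_*^{12}=K^{-12}$. Let $\Lambda=(\log N)^2$. By Bernstein's inequality, \eqref{P1} fails for a given $\varphi$ with probability $\lesssim e^{-c\Lambda}$. It implies \eqref{P2}. It remains to prove a similar bound for \eqref{P3}, with $\varphi$ and $\delta$ fixed.

\textit{Step 1. Chains.} Suppose $\delta_j>\delta$. Consider the last step at which $\delta_j$ was raised, to the value $\kappa_{jk}$. The pair $j,k$ stays linked, so $\delta_k\ge\delta_j$. The link at that step shows that either $b_{jk}\le K^2\kappa_{jk}$, or $K^2\kappa_{jk}<b_{jk}\le K\delta_k$. In the second case $\delta_k>K\delta_j$, and we repeat the argument with $k$. We obtain distinct particles $j=j_0,\dots,j_{l+1}$. Writing $\kappa_q,b_q,w_q$ for the quantities of the pair $j_q,j_{q+1}$, we have
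\begin{equation}\label{chain}
\kappa_0>\delta,\qquad\kappa_{q+1}>K\kappa_q\ \text{ and }\ b_q\le K\kappa_{q+1}\ \text{ for }q<l,\qquad b_l\le K^2\kappa_l .
\end{equation}
We call any sequence of distinct labels with \eqref{chain} a chain. Since $w_q\le h/(K^4\kappa_q)$, a chain lies within $2W$ of its first label, where $W=h/(K^4\delta)$.

Let $S$ be the sum of $\varphi$ over the labels which start a chain. It can only increase when labels are added. Hence, at the cost of a factor $2$ in probability, we may replace the $N$ labels by a Poisson process whose intensity is $2N$ times the law of a label.

\textit{Step 2. The mean.} Fix the first label, and fix dyadic numbers $\lambda_q\ge1$ with $\lambda_qh\le\kappa_q<2\lambda_qh$. By the Mecke formula \cite{LPe}, the mean number of such chains is the integral over the other labels against the intensity. We integrate them one at a time, starting from the last, and use Lemma \ref{encounter}(b). The result is at most
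\[
CK^{-12}\lambda_l^{-2}\prod_{q<l}\big(CK^{-14}\lambda_{q+1}^2\lambda_q^{-4}\big)\le(CK^{-12})^{l+1}\lambda_0^{-2}.
\]
Each $\lambda_q$ takes $O(\log N)$ values. Summing over these and over $l$, we get $\EE S\lesssim NK^{-11}(h/\delta)^2\|\varphi\|_*$.

\textit{Step 3. Concentration.} We use Chernoff's bound in the following form. A sum of independent variables with values in $[0,L]$, or a Poisson sum of such values, exceeds twice its mean plus $\Lambda L$ with probability at most $e^{-\Lambda}$.

Divide the label space into cubes $Q$ of side $W$, and write $S=\sum_QS_Q$ according to the first label. Only polynomially many cubes matter. Since $S_Q\le\sum_{z_j\in Q}\varphi(z_j)$, outside probability $Ce^{-c\Lambda}$ all $S_Q$ are at most
\[
L=CNW^3\|\varphi\|_*+\Lambda\|\varphi\|_\infty .
\]
By Step 1, $S_Q$ depends only on the labels within $2W$ of $Q$. So the cubes split into a bounded number of families, within each of which the variables $\min(S_Q,L)$ are independent. Hence $S\lesssim\EE S+\Lambda L$ outside probability $Ce^{-c\Lambda}$. As $W^3\le K^{-12}(h/\delta)^2$, this proves \eqref{P3}.
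\end{proof}

Every function to which we apply \eqref{P1}--\eqref{P3} below is determined by a bounded number of grid points in bounded sets and dyadic numbers between $h$ and $1$. We take all of them as $\mathcal P$, and work on the event of Proposition \ref{typical}. The rest of the argument is deterministic.

\section{Estimate of the microscopic field}

Define the excess impulse on particle $i$, and an allowance for its image force, by
\[
\mathcal I_i(t)=\int_0^t\one_{i\text{ alive}}\,\sL(v_i)(\chi_r*F^N-G)(s,x_i)\,ds,\qquad
\sigma_i(t)=\frac KN\int_0^t\frac{\one_{i\text{ alive}}\,ds}{(x_{i,3}+r)^2}.
\]
In this section we assume that for $0\le t\le T^*$ and all $i$,
\begin{equation}\label{boot}
\|\chi_r*F^N(t)-G(t)\|_{L^\infty(\cB\cap\O)}\le K^{-1},\qquad|\mathcal I_i(t)|\le\Theta(t)\delta_i+\sigma_i(t).
\end{equation}
Set $\xi_i=x_i-\bar x_i$ while $i$ is alive and $t\le T^*$. Extend $\xi_i$ continuously, as a constant before and after this interval, and set $X_i=\bar X_i+\xi_i$. If $t_i^0>T^*$ we take $\xi_i=0$.

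\begin{lemma}\label{deviation}
Each $X_i$ is a world line. For $0<t<T^*$ it is above the wall exactly when $i$ is alive. While $i$ is alive and $t\le T^*$,
\begin{equation}\label{dev}
\int_{t_i^0}^t|v_i-\bar v_i|\,ds\lesssim\frac{\Theta(t)\delta_i}\Gamma,\qquad|v_i-\bar v_i|\le C\Theta(t)\delta_i+\frac{K^{-3}h}{|\bar v_{i,3}|+\sqrt h}.
\end{equation}
The right sides also bound $|\xi_i|$ and $|\dot\xi_i|$ at all times. Moreover
\begin{equation}\label{dev2}
|\xi_i|+|\dot\xi_i|\le w_*/K,\qquad|\xi_i(t)-\xi_i(t')|\le K\delta_i|t-t'|+h .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{boot} and \eqref{layer}, Lemma \ref{velocity} applies to each particle. Gronwall's inequality gives $|x_i-\bar x_i|+|v_i-\bar v_i|\lesssim K^{-1}(t-t_i^0)$. At a removal time we have $-v_{i,3}=\alpha\gtrsim t_i^1-t_i^0$. Hence $\bar v_{i,3}<0$ and $\bar x_{i,3}<c_1$ at that time, and $X_{i,3}$ decreases afterwards. If instead $i$ is alive at $T^*$, then $X_i$ follows a small translate of $\bar x_i$ after $T^*$, and by \eqref{layer} it cannot return once it has crossed the wall. This proves the first two assertions.

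The function $\Theta\delta_i+\sigma_i$ is nondecreasing, so Gronwall's inequality also gives $|v_i-\bar v_i|\lesssim\Theta\delta_i+\sigma_i$. By Lemma \ref{velocity} and $1/(Nr)=K^{-50}h$,
\begin{equation}\label{sigma}
\sigma_i(t)\lesssim\frac{K^{-49}h}{|v_{i,3}(t)|+\sqrt h},\qquad(t-t_i^0)\,\sigma_i(t)\lesssim K^{-49}h .
\end{equation}
In particular $|v_i-\bar v_i|\le\sqrt h$, so $v_{i,3}$ may be replaced by $\bar v_{i,3}$ in \eqref{sigma}. Now \eqref{dev} and \eqref{dev2} follow.
\end{proof}

For a quantity $U[X]$ we write $\Delta U=\frac1N\sum_jU[X_j]-\EE\,U[\bar X]$. By \eqref{micro} and uniqueness for \eqref{Maxwell},
\begin{equation}\label{difference}
F^N-\chi_r*F^G=\chi_r*\Delta\cF,\qquad\chi_r*F^N-G=\psi_r*\Delta\cF\qquad\text{on }[0,T^*]\times\bar\O .
\end{equation}

\begin{lemma}\label{pointwise}
If $U$ has order $m$, then $|\Delta U(t,x)|\lesssim r^{1-m}\Theta(t)\delta_0/\Gamma$ on $[0,T^*]\times(\cB\cap\bar\O)$.
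\end{lemma}

\begin{proof}
It suffices to consider grid points. By \eqref{decay}, $V=r^{m-1}U$ is bounded by $C/r$, and $\EE|V[\bar X]|^2\lesssim1$. So \eqref{P1} gives
$|\frac1N\sum_jV[\bar X_j]-\EE V[\bar X]|\le Kh$.

To estimate $V[X_j]-V[\bar X_j]$ we use Lemma \ref{compare} with $x'=x$. By \eqref{close}, $r^{m-1}\mathsf c$ is at most
\[
Cr^{m-4}\min(d,r)^{3-m}\one_{|x-\bar x(t)|\le C(d+r)} .
\]
This function has $\|\cdot\|_*\lesssim d$, since $d^2\le r$. Also $\|r^{m-1}\mathsf f\|_*\lesssim d+\eta/\Gamma$. All majorants may be truncated at $C/r$, and then the last terms in \eqref{P2} and \eqref{P3} are less than $h$.

By \eqref{P2}, the terms $\mathsf g(z_j)$ contribute $O(h)$ in total. For the particles with $\delta_j=\delta_0$, take $\eta=C\Theta(t)\delta_0$ and $d=\eta/\Gamma$. By \eqref{P2} they contribute $O(\Theta(t)\delta_0/\Gamma)$. For those with $\delta<\delta_j\le2\delta$, where $\delta$ is a level, take $d=\eta=K\delta$. By \eqref{P3} they contribute $O(h)$. There are $O(\log N)$ levels, and the lemma follows.
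\end{proof}

The next proposition is the main estimate. Let $\mathcal J_i$ be the set of indices other than $i$ and its twin, if there is one. Let $\Delta_i$ be defined as $\Delta$, with the sum restricted to $\mathcal J_i$.

\begin{proposition}\label{impulse}
For $t_i^0\le t\le\min(t_i^1,T^*)$,
\[
\Big|\int_{t_i^0}^t\sL(v_i)\,\psi_r*\Delta_i\cF(s,x_i(s))\,ds\Big|\lesssim\e_N\Theta(t)\delta_i .
\]
\end{proposition}

\begin{proof}
\textit{Step 1. Integration along the trajectory.} By \eqref{receiver} the integral equals
\[
\Big[\Delta_i\cW(s,x_i,v_i)\Big]_{t_i^0}^t-\int_{t_i^0}^t\dot v_i\cdot\nabla_v\Delta_i\cW\,ds+\int_{t_i^0}^t\Delta_i\cN(s,x_i,v_i)\,ds .
\]
Lemma \ref{pointwise} also holds for $\Delta_i$, since at most two terms of size $C/(Nr^m)$ are omitted. Thus the first two terms are $O(\Theta(t)\delta_0/\Gamma)$, and $|\nabla_v\Delta_i\cN|\le1$. Let $z$ be a grid point nearest to $z_i$. By \eqref{dev}, we may replace $v_i(s)$ by $\bar v(s;z)$ in the last term, at the cost $O(\Theta(t)\delta_i/\Gamma)$. We omit this argument of $\cN$ from now on.

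\textit{Step 2. Time windows.} Let $a$ be the dyadic number with $a\le\sqrt{h\delta_i}<2a$. Then $K^{10}h/2\le a\le K^{-10}\delta_i$. Set
\[
\ell=\frac h{Ka},\qquad L=NK^{-7}a .
\]
The length $\ell$ is comparable to $a/(K\delta_i)$. Divide $[0,T]$ into equal windows $I$ of length between $\ell$ and $2\ell$. Let $I'=I\cap[t_i^0,t]$, with its end points moved inward to the grid. By \eqref{dev2}, $\xi_i$ varies by $O(a)$ on $I$. So for each window with $I'\neq\emptyset$ there is a grid point $y$, with $|y|\le K\delta_i/8$, such that
\[
\gamma(s)=\bar x(s;z)+y\quad\text{satisfies}\quad\gamma_3\ge0,\quad|\gamma-x_i|\lesssim a\quad\text{on }I' .
\]
Define
\[
A_j=\int_{I'}\cN[X_j](s,x_i(s))\,ds,\qquad\varphi(z')=\int_{I'}\cN[\bar X_{z'}](s,\gamma(s))\,ds .
\]

\textit{Step 3. Exceptional particles.} Let $j\in\mathcal J_i$. Then $w_{ij}>w_*$, and Lemma \ref{encounter}(a) applies by \eqref{dev2}. It gives
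\begin{equation}\label{kick}
H_j:=\int_0^T\Big(\frac1{(|X_i-X_j|+r)^2}+\frac1{(|\gamma-\bar x_j|+r)^2}\Big)ds\lesssim\frac1{rw_{ij}} .
\end{equation}
If $i,j$ are not linked, both distances are at least $b_{ij}/2$, and $b_{ij}w_{ij}>h/K^2$. In that case $H_j\lesssim K^2/h\lesssim L/K$.

Call $j\in\mathcal J_i$ \emph{exceptional} if it is linked to $i$ and $w_{ij}\le h/a$. Let $\mathcal R$ consist of the other indices in $\mathcal J_i$. By \eqref{decay} and the two bounds on $H_j$,
\begin{equation}\label{trunc}
|A_j|+|\varphi(z_j)|\le L\qquad\text{for }j\in\mathcal R .
\end{equation}

An exceptional $j$ has $b_{ij}\le K^2\max(\delta_i,\delta_j)$. We count these indices with Lemma \ref{encounter}(b). By \eqref{P2}, the number with $\delta_j\le\delta_i$ is at most $CN(K^2\delta_i)^2(h/a)^4+K\lesssim K^4$. By \eqref{P3}, the number with $\delta_j>\delta_i$ and $\delta<\delta_j\le2\delta$ is at most $CK^{-6}+K$. Hence at most $K^5$ indices lie outside $\mathcal R$.

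By \eqref{kick}, each exceptional particle contributes at most
\[
\frac C{Nrw_{ij}}=CK^{-46}\kappa_{ij}\le CK^{-46}\delta_i
\]
over the whole time interval. Together they contribute $O(\delta_i/K)$. It remains to estimate, for each window, the three terms
\begin{equation}\label{three}
\Big(\frac1N\sum_{j\in\mathcal R}\varphi(z_j)-\EE\varphi\Big)+\Big(\EE\varphi-\int_{I'}\EE\,\cN[\bar X](s,x_i)\,ds\Big)+\frac1N\sum_{j\in\mathcal R}\big(A_j-\varphi(z_j)\big).
\end{equation}

\textit{Step 4. The first two terms.} We claim that $\EE|\varphi|^2\lesssim\log N$. For $|z'-z|\ge w_*$, decompose dyadically according to the size $W$ of $|z'-z|$ and the size $b$ of $r+\min|\gamma-\bar x(\cdot;z')|$. By Lemma \ref{encounter} each piece contributes $\lesssim(Wb)^{-2}b^2W^4=W^2$. The ball $|z'-z|<w_*$ contributes $\lesssim w_*^3/r\le1$, by \eqref{decay}, the Cauchy-Schwarz inequality and Lemma \ref{cone}. This proves the claim.

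Apply \eqref{P1} to $\varphi\one_{|\varphi|\le L}$. By \eqref{trunc}, the truncation does not affect the indices in $\mathcal R$. It changes the mean by at most $C(\log N)/L\le h$. The indices outside $\mathcal R$ contribute at most $K^5L/N$ to the truncated sum. So the first term of \eqref{three} is $O(K^{-2}a)$.

For the second term, use Lemma \ref{compare} with $\xi=0$, $\eta=0$ and $d=Ca$. By \eqref{close} we have $\EE\mathsf c\lesssim d$. The second term is therefore $O(\ell a\log N)$.

\textit{Step 5. The third term.} We apply Lemma \ref{compare} with $x=\gamma(s)$ and $x'=x_i(s)$. Let $\Theta_I=\max_I\Theta$. The \emph{main class} consists of the $j\in\mathcal R$ with $\delta_j\le\delta_0+a$. For it we take
\[
\eta=C\Theta_I(\delta_0+a),\qquad d=\eta/\Gamma+Ca,\qquad\tilde I=I .
\]
The other indices are grouped by levels, $\delta<\delta_j\le2\delta$. For such a class we take $d=\eta=K\delta$ and $\tilde I=[0,T]$. We claim that in every class
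\begin{equation}\label{closeint}
\int_{I'}\mathsf c\,ds\lesssim\mathsf k(z_j),\qquad\mathsf k(z'):=\frac{\min(d,r)}{r^2(d+r)}\int_{\tilde I}\one_{|\gamma(s)-\bar x(s;z')|\le C'(d+r)}\,ds .
\end{equation}
For $d\le r$ this is the first bound in \eqref{close}. Let $d>r$. The left side vanishes unless $|\gamma-\bar x_j|\le Cd$ at some time in $I'$, and it is $\lesssim H_j\lesssim1/(rw_{ij})$. The relative speed of $\gamma$ and $\bar x_j$ is $O(w_{ij})$. So they stay within $2Cd$ for a time $\gtrsim d/w_{ij}$ inside $\tilde I$, provided $d/w_{ij}\lesssim|\tilde I|$. In the main class, $d>r$ forces $d\le Ka$, and $w_{ij}\ge K^2\delta_i$, so $d/w_{ij}\lesssim\ell$. In the other classes $d\le w_*$. This proves \eqref{closeint}. By Lemma \ref{cone}, $\|\mathsf k\|_*\lesssim|\tilde I|(d+d^2/r)$.

We have bounded $|A_j-\varphi(z_j)|$ by $\int_{I'}(\mathsf f+\mathsf g)\,ds+C\mathsf k$, which within each class is a function of the label $z_j$ alone. By \eqref{trunc}, each summand may be truncated at $L$. The last terms in \eqref{P2} and \eqref{P3} are then at most $K^{-6}a$. By \eqref{P2}, the main class and all the terms $\mathsf g$ contribute
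\[
\lesssim\ell\Big(d\log N+\frac\eta\Gamma+\frac{d^2}r+h\Big)+K^{-6}a\lesssim\ell\Big(\frac{\log N}\Gamma\Theta_I\delta_0+\frac{\delta_i}K\Big)+K^{-6}a .
\]
For any other class the majorant has $\|\cdot\|_*\lesssim K\delta\log N+K^2\delta^2/r\lesssim K^2\delta^2/h$. By \eqref{P3} that class contributes $\lesssim K^{-8}h+K^{-6}a$.

\textit{Step 6. Summation.} Altogether \eqref{three} is bounded by a constant times
\[
\ell\,\frac{\log N}\Gamma\,\Theta_I\delta_0+\frac{\ell\delta_i}K+\frac a{K^2}.
\]
There are $O(K\delta_i/a)$ windows. Since $\Gamma\ell\le1$, the sum of $\ell\Theta_I$ over those which meet $[0,t]$ is $O(\Theta(t)/\Gamma)$. Finally $\Gamma^{-2}\log N=\e_N$, and the proposition follows.
\end{proof}

\section{Self-force, twins, and the mean-field limit}

It remains to estimate the forces exerted on a particle by itself and by its twin. Absolute bounds do not suffice for these, and we use the oddness of $\mathcal C_u$.

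\begin{lemma}\label{twin}
Under \eqref{boot}, for all $i$ and $t\le T^*$,
\[
|\mathcal I_i(t)|\lesssim\e_N\Theta(t)\delta_i+K^{-1}\sigma_i(t).
\]
\end{lemma}

\begin{proof}
Since $\mathcal C_u(0)=0$, Lemma \ref{LW} bounds the impulse of $i$ and its image on $i$ by $C/(Nr)+CK^{-1}\sigma_i(t)$. If $i$ has no twin, the lemma follows from \eqref{difference} and Proposition \ref{impulse}.

Let $j$ be the twin of $i$, so that $\delta_i=\delta_j=\delta_*$. Fix $t\le T^*$. While both are alive, set $D=x_i-x_j$, $u=v_i-v_j$, and
\[
P_i=\frac1N\sL(v_i)\mathcal C_{\hat v_j}(D),\qquad P_j=\frac1N\sL(v_j)\mathcal C_{\hat v_i}(-D).
\]
At other times set $P_i=P_j=0$. By Proposition \ref{impulse}, Lemma \ref{LW} and \eqref{sigma},
\[
\Big|\mathcal I_k(s)-\int_0^sP_k\Big|\le\mathsf e:=C\e_N\Theta(t)\delta_*\qquad\text{for }k=i,j,\ \ s\le t .
\]
It is enough to show that $|\int_0^tP_i|\lesssim\mathsf e$. Note that $\mathsf e\ge K^{-4}\sqrt h$.

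By oddness, $|P_i+P_j|\lesssim|u|/(Nr^2)\lesssim K^{-100}w_*$, which is less than $\mathsf e$. Hence on any interval $[s_1,s_2]\subset[0,t]$ on which both are alive,
\begin{equation}\label{relative}
\Big|u(s_2)-u(s_1)-2\int_{s_1}^{s_2}P_i\Big|\lesssim\mathsf e+\int_{s_1}^{s_2}(|D|+|u|)\,ds .
\end{equation}
Cut their common life span into a bounded number of intervals $I$ of small fixed length, and let $M$ be a large constant. If $|D|+|u|\le M\mathsf e$ on all of $I$, then \eqref{relative} gives $|\int_IP_i|\lesssim M\mathsf e$.

Otherwise $w:=|D(s_1)|+|u(s_1)|>M\mathsf e$ for some $s_1\in I$. Let $I_1\subset I$ be any interval containing $s_1$ with $\int_{I_1}|P_i|\le\mathsf e$. By \eqref{relative}, $(D,u)$ varies on $I_1$ by only a small fraction of $w$. Moreover $\dot D=\mathsf Au$, where $\mathsf A$ is an average of the matrices $\nabla_v\hat v$, and so is bounded and uniformly positive definite. Thus on $I_1$ either $|D|\gtrsim w$, or the component of $\dot D$ along $u(s_1)$ is $\gtrsim w$. In both cases
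\[
\int_{I_1}|P_i|\lesssim\frac1N\int_{I_1}\frac{ds}{(|D|+r)^2}\lesssim\frac1{Nrw}\le K^{-42}\mathsf e .
\]
By continuity we may take $I_1=I$. Summing over the intervals $I$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
The event of Proposition \ref{typical} has probability at least $1-CK^{-12}\ge1-N^{-(1-2\beta)/10}$. On it, \eqref{crude} and Lemma \ref{pointwise} show that under \eqref{boot},
\begin{equation}\label{improved}
|\chi_r*\Delta\cF|+|\psi_r*\Delta\cF|\le C\Theta(T)\delta_0/r\le K^{-29}\qquad\text{on }[0,T^*]\times(\cB\cap\O).
\end{equation}
At $t=0$ this holds without any assumption, since all $\xi_j$ vanish. All quantities in \eqref{boot} are continuous in time. By \eqref{difference}, \eqref{improved} and Lemma \ref{twin}, both inequalities in \eqref{boot} are strict on any interval $[0,T^*]$ on which they hold. Hence they hold on $[0,T]$.

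Now \eqref{res1} follows from \eqref{difference}, \eqref{improved} and Proposition \ref{meanfield}, because $K^{-29}\le N^{-(1-2\beta)/4}$. By Lemma \ref{deviation}, each particle stays within $\sqrt h=N^{-1/4}$ of $(\bar x_i,\bar v_i)$ while alive. The characteristics of $G$ and $F$ differ by $O(r)$. This gives the assertion on trajectories.

Finally, let $t'$ be a grid time nearest to $t$. Particle $i$ is alive at time $t$ exactly when $\bar x_{i,3}(t')>0$, unless $|\bar x_{i,3}(t')|\le2\sqrt h$. Include the functions $\one_{|\bar x_3(t')|\le2\sqrt h}$ and $\one_{\bar x_3(t')>0}\Psi(\bar x(t'),\bar v(t'))$ in $\mathcal P$. By \eqref{P1} and \eqref{P2}, the sum in \eqref{res2} equals $\iint f^G(t)\Psi+O(\sqrt h)$. Proposition \ref{meanfield} then gives \eqref{res2}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
Repeat the proof with all particles alive on $[0,T]$. Omit the operator $\mathsf M$, the indicators $\one_{X_3>0}$, and the boundary term in Proposition \ref{meanfield}. The last integral in Lemma \ref{LW} is then absent, and we take $\sigma_i=0$. Condition \eqref{sign} and Lemma \ref{velocity} were used only for crossings of the wall and for $\sigma_i$. All other steps are unchanged.
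\end{proof}

\end{document}
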